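# Suslin's conjecture on SK₁ for p-adic curves and Iwasawa algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $SK_1(A)=1$ for every central simple algebra $A$ over the function field of a $p$-adic curve, or over a finite extension of $\operatorname{Frac}\mathbb Z_p[[T]]$. We also determine the reduced norms of $A$. There is no restriction on $p$ or on the index. In particular, the uniqueness assertion in the Ritter–Weiss main conjecture of equivariant Iwasawa theory holds.

## 1. Introduction

For a field $k$ of characteristic $0$, put $H^3(k)=H^3(k,\mathbb Q/\mathbb Z(2))$. A central simple $k$-algebra $A$ gives a complex
$$1\to K_1(A)\xrightarrow{\ \mathrm{Nrd}\ }k^\times\xrightarrow{\ \cup[A]\ }H^3(k).\tag{$*$}$$
The kernel of $\mathrm{Nrd}$ is $SK_1(A)$. Suslin conjectured that it is trivial when $\operatorname{cd}k\le3$ [Su2]. Exactness at $k^\times$ is called *Rost injectivity*.

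Let $p$ be any prime. Throughout, we are in one of two situations:

- $R=\mathbb Z_p$ and $F$ is a finite extension of $\mathbb Q_p(T)$;
- $R=\mathbb Z_p[[T]]$ and $F$ is a finite extension of $\operatorname{Frac}R$.

In both, $\operatorname{cd}F=3$.

**Theorem A.** $SK_1(A)=1$ for every central simple $F$-algebra $A$.

**Theorem B.** For every central simple $F$-algebra $A$, an element $a\in F^\times$ is a reduced norm if and only if $a\cup[A]=0$. If $R=\mathbb Z_p$, this holds if and only if $a$ is a reduced norm over the completion of $F$ at every discrete valuation.

**Theorem C.** Let $G=H\rtimes\mathbb Z_p$ with $H$ finite, and let $QG$ be the total ring of fractions of $\mathbb Z_p[[G]]$. Then $SK_1(QG)=1$. Hence the element of $K_1(QG)$ predicted by the main conjecture of [RW1] is unique whenever it exists.

### Previous results

The group $SK_1(A)$ is trivial for square-free index (Wang) and when $\operatorname{cd}k\le2$ [Su1, Ya]. Suslin's conjecture is known for index $4$ (Rost, Merkurjev [Me]), for tame algebras over certain henselian fields [So], and over two-dimensional local fields [Ma]. Over function fields of $p$-adic curves, Bhaskhar [Bh] proved it for prime exponent $\ell\ne2,p$, provided $\mu_{\ell^2}\subset F$. Pei [Pe] proved a unitary analogue for exponent $2$ and odd $p$.

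Rost injectivity is known for square-free index [MS] and over two-dimensional local fields [K1]. Parimala, Preeti and Suresh [PPS] proved Theorem B for $p$-adic curves when the period is prime to $p$. The remaining case was predicted in [Hu]. Theorem B completes the case $SL_1(A)$ of the Hasse principle conjectured in [CPS].

Theorem C was known in special cases, for example when $p$ does not divide the order of $[G,G]$ [JN]. For odd $p$, work of Ritter–Weiss and Lau [La] reduces uniqueness to an explicit family of cyclic algebras [RW2, Theorem 1A]. The 2026 paper [RW2] carries out part of a filtration argument for that family and leaves the problem open.

### Method and dependencies

Section 2 uses an idea of Witte [Wi], which builds on Schneider–Venjakob. Let $B$ be a skew power series ring over $B_0$ whose twisting automorphism is conjugation by $\gamma$. A module $M$ has the resolution
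$$0\to B\hat\otimes_{B_0}M\xrightarrow{\ 1-\gamma^{-1}\otimes\gamma\ }B\hat\otimes_{B_0}M\to M\to0.$$
The first arrow, the *characteristic map*, is natural in $M$, so isomorphisms of modules give relations in $K$-theory.

We use characteristic maps where they are *invertible*. In §2, rank one modules supported outside the open unit disc give units $1-u\gamma$. Their naturality supplies the relations needed for the algebras of [RW2]. In §3, polynomials in a matrix $a$ deform one expression of an element as a product of commutators into another. These deformations allow us to patch such expressions.

Theorem A uses one result from a recent preprint.

**Theorem M** (Matsukawa [Ma, Theorem 4.2.1]). For a central simple algebra $A$ over a two-dimensional local field $k$, the reduced norm $K_2(A)\to K_2(k)$ is injective.

It enters only in the last step of §6. Theorem B does not depend on it. Theorem C follows from Theorem A, but §2 also proves the Ritter–Weiss uniqueness assertion ($p$ odd) without Theorem M.

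## 2. The Ritter–Weiss algebras

**Theorem 2.1.** Let $E/E_0$ be a totally ramified cyclic extension of $p$-adic fields, of degree $n=p^s$, with group $\mathcal G=\langle\tau\rangle$. Let $\Lambda=\mathcal O_{E_0}[[T]]$, and let $D$ be the cyclic algebra $(E/E_0,\tau,1+T)$ over $\operatorname{Frac}\Lambda$. Then $SK_1(D)=1$.

By [RW2, Theorem 1A], uniqueness for odd $p$ follows from the cases $E_0=L(\mu_{p^r})$, $E=L(\mu_{p^{r+s}})$, with $L/\mathbb Q_p$ unramified and $r\ge1$.

*Proof.* Let $B=\bigoplus_{0\le m<n}\mathcal O_E[[T]]\gamma^m$, where $\gamma b=\tau(b)\gamma$ and $\gamma^n=1+T$. Let $\Pi$ be a uniformizer of $E$ and $\mathbb F$ its residue field. Then $\bar B=B/\Pi B=\mathbb F[[\gamma-1]]$, so $B$ is a noetherian local ring of finite global dimension.

*Reduction to units.* The ring $B[1/p]$ is Azumaya over the Dedekind ring $\Lambda[1/p]$. In its localization sequence, the boundary at a prime $\mathfrak p$ is proportional to $v_{\mathfrak p}\circ\mathrm{Nrd}$. Thus $SK_1(D)$ comes from $K_1(B[1/p])$. By localization at $\Pi$, the latter group is generated by $B^\times$ and $\Pi$. So it suffices to treat $x\in B^\times$ with $\mathrm{Nrd}\,x=1$. Since $\mathrm{Nrd}\,x$ reduces to $\bar x^{\,n}$, we have $x\in1+\Pi B$.

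We have $K_1(B)=\varprojlim K_1(B/\mathrm{rad}^jB)$ by [FK, 1.5.1]. Hence the preimage $\mathcal N\subset B^\times$ of the subgroup $\{[\Pi,u]:u\in B^\times\}$ of $K_1(B)$ is closed. It dies in $K_1(D)$.

Choose $\varpi_i\in E$ of valuation $i\ge1$, and call $\bar y\in\bar B$ the *leading term* of $1+\varpi_iy$. Let $\mathcal N_i\subset\bar B$ be the closed group of leading terms of $\mathcal N\cap(1+\Pi^iB)$. Since $\mathcal N$ is closed, it suffices to prove:

> If $x\in1+\Pi^iB$ has reduced norm $1$, its leading term lies in $\mathcal N_i$.

*Characteristic units.* Let $E_0'/E_0$ be finite unramified, with residue field $\mathbb F'$, and put $E'=EE_0'$. Take a unit $c\in E_0'$ with $\bar c\ne1$, and $a=1+\varpi_i\alpha\in U^i_{E'}$. Put
$$h=(1-ca\gamma)(1-c\gamma)^{-1},\qquad\text{so that}\qquad \mathrm{Nrd}\,h=\frac{1-c^nN(a)\gamma^n}{1-c^n\gamma^n}.\tag{1}$$
The leading term of $h$ is $\bar\alpha\epsilon_c$, where $\epsilon_c=\gamma/(\gamma-\bar c^{-1})$. By elementary row operations, the transfer of $h$ to $K_1(B)$ is represented by an element of $1+\Pi^iB$ with leading term $\mathrm{Tr}_{\mathbb F'/\mathbb F}(\bar\alpha\epsilon_c)$.

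These traces include all $\gamma g/f$ with $f\in\mathbb F[\gamma]$ irreducible, $\deg f\ge2$ and $\deg g<\deg f$. They are therefore dense in $\bar B$. So the transfers of levels $\ge i$ topologically generate $1+\Pi^iB$.

If $N(a)=1$, write $a=\tau(b)/b$. Then $1-ca\gamma=b^{-1}(1-c\gamma)b$, which is the naturality of the characteristic map. Transfer commutes with conjugation by $\Pi$, so
$$N(a)=1\ \Longrightarrow\ \mathrm{Tr}(\bar\alpha\epsilon_c)\in\mathcal N_i.\tag{2}$$

Let $\Psi$ be the Herbrand function. We use the description of the norm in [Se, V §6, XV §2].

*Case $\Psi(j-1)<i<\Psi(j)$.* Here
$$N(U^i_{E'})\subset U^j_{E'_0}\cap N(E'^\times)=N(U_{E'}^{\Psi(j)}).$$
So every $\bar\alpha$ comes from an $a$ of norm $1$. By (2) and density, $\mathcal N_i=\bar B$.

*Case $i=\Psi(j)$.* By (1) and topological generation, $\mathrm{Nrd}$ induces a continuous additive map $\nu:\bar B\to\mathbb F[[T]]$ from level $i$ to level $j$. We must show that $\ker\nu\subset\mathcal N_i$.

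Write the $i$th ramification group as $\mathcal G_i=\langle\tau^{p^r}\rangle$, with $0\le r\le s$. If $\mathcal G_i\neq\mathcal G_{i+1}$, take $\varpi_i=\rho(\Pi)/\Pi-1$ with $\rho\in\mathcal G_i\smallsetminus\mathcal G_{i+1}$. Up to a nonzero constant, the graded norm of $E'/E'_0$ is
$$\alpha\mapsto\alpha^{p^{s-r}}\ \text{ if }\mathcal G_i=\mathcal G_{i+1},\qquad \alpha\mapsto(\alpha^p-\alpha)^{p^{s-r-1}}\ \text{ otherwise.}$$

Let $C(\sum_{0\le m<p}y_m^p\gamma^m)=y_0$ be the Cartier operator. Its fixed points are the elements $\gamma f'/f$ with $f$ a unit, and $\epsilon_c$ is one of them. By (1) and density, $\nu(y)$ is a nonzero multiple of $(C^ry)^n$ in the first case, and of $((1-C)C^ry)^n$ in the second. So $\ker\nu$ is $\ker C^r$ or $\ker C^r+\ker(1-C)$, respectively.

The group $\ker C^r$ is topologically spanned by the $\mathbb F\gamma^m$ with $p^r\nmid m$. For such $m$, the element $d=\tau^m(\Pi)/\Pi-1$ has valuation $<i$. Take $b\in E$ with $v(bd)=i$. Then $\Pi^{-1}(1+b\gamma^m)\Pi\,(1+b\gamma^m)^{-1}$ lies in $\mathcal N$ and is congruent to $1+bd\gamma^m$ modulo $\Pi^{i+1}$. Hence $\ker C^r\subset\mathcal N_i$.

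In the second case, apply (2) to $a=1+\varpi_i$. It shows that $\gamma f'/f\in\mathcal N_i$ for every polynomial unit $f$, and hence for every unit. ∎

## 3. Patching commutators

A *patching square* consists of rings $F\subset F_1,F_2\subset F_0$. Here $F_0$ is a finite product of complete discretely valued fields, $F_1$ and $F_2$ are finite products of fields, and:

- **(P1)** $F_1\cap F_2=F$.
- **(P2)** $F_1$ is dense in $F_0$.
- **(P3)** There is an additive Lipschitz map $q:F_0\to F_1$ with $q(w)-w\in F_2$ for all $w$.

Put $A_i=A\otimes_FF_i$.

**Proposition 3.1.**

(a) If $SK_1(A_0)=1$, an element of $F^\times$ that is a reduced norm from $A_1$ and from $A_2$ is a reduced norm from $A$.

(b) If $K_2(A_0)$ is generated by the products $\{\lambda,u\}$ with $\lambda\in F_0^\times$ and $u\in A_0^\times$, then $K_1(A)\to K_1(A_1)\times K_1(A_2)$ is injective.

The proof borrows from field patching [HHK, Kr], from Gromov's sprays and Goldman's twist flows, and from the stable classification of surface group homomorphisms of Livingston and Dunfield–Thurston [DT].

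Let $Y$ be open in an affine space over $F$, and let $\mu:Y\to Z$ be a morphism. A *family* is an $F$-isomorphism $(s,y)\mapsto(s,\Phi(s,y))$ between two open subsets of $\mathbb A^e\times Y$, both surjecting onto $Y$, such that $\mu(\Phi(s,y))=\mu(y)$. We allow $e=0$.

Families can be inverted, and composed with independent parameters. So we get an equivalence relation on $Y(F_0)$: write $y\sim y'$ if $y'=\Phi(s,y)$ for some family $\Phi$ and some $s\in F_0^e$.

**Lemma 3.2.** If $y_1\in Y(F_1)$, $y_2\in Y(F_2)$ and $y_1\sim y_2$, then $\mu(y_1)=\mu(y)$ for some $y\in Y(F)$.

*Proof.* Write $y_2=\Phi(s_0,y_1)$. For a family $\Theta$, consider the generic rank of $v\mapsto\Theta(v,y_2)$ over each factor of $F_0$. Replacing $\Theta$ by $\Theta'\circ\Theta$ does not lower these ranks. Choose $\Theta$ maximizing their sum, so that such a replacement changes none of them. After translating $v$ by a vector over $F$, we may assume that $\Theta(\cdot,y_2)$ is defined and has its generic rank at $v=0$, on every factor.

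Put $f(v,s)=\Theta(v,\Phi(s,y_1))$. This map arises from the family $\Theta\Phi\Phi^{-1}\Theta^{-1}\Theta$, applied to $y_2$, by fixing some parameters. So its rank is nowhere larger than the rank of $f(\cdot,s_0)$ at $0$.

The constant rank theorem, valid in characteristic $0$, now factors $f$ near $(0,s_0)$ through an analytic submersion $g$ such that $g(\cdot,s_0)$ is also a submersion. Choose a linear map $l$ such that $H(v)=(g(v,s_0),l(v))$ is a local isomorphism. Put $\theta(v,s)=H^{-1}(g(v,s),l(v))$. Then
$$f(v,s)=f(\theta(v,s),s_0),\qquad\theta(v,s_0)=v.$$

Let $\eta_s(v)=\theta(v,s)-v$. On a fixed small ball, the supremum and the Lipschitz constant of $\eta_s$ tend to $0$ as $s\to s_0$. By (P2), choose $s$ over $F_1$ very close to $s_0$. The contraction principle gives a solution of $w=-\eta_s(q(w))$.

Then $v_1=q(w)$ has coordinates in $F_1$, while $v_2=\theta(v_1,s)=q(w)-w$ has coordinates in $F_2$. So
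$$y=\Theta(v_1,\Phi(s,y_1))=\Theta(v_2,y_2)$$
lies in $Y(F_1)\cap Y(F_2)=Y(F)$. ∎

*Proof of Proposition 3.1.* (a) Take $Y=GL_m(A)$ with $m$ large, and $\mu=\mathrm{Nrd}$. Two points of $Y(F_0)$ with the same reduced norm differ by a product of elementary matrices. Multiplication by such a product, with its entries as parameters, is a family. Apply Lemma 3.2.

(b) Write ${}^ab=aba^{-1}$ and $[a,b]={}^ab\,b^{-1}$. For a sequence of pairs $\mathbf t=(a_1,b_1)\cdots(a_r,b_r)$, put $\mu(\mathbf t)=\prod[a_i,b_i]$. This defines $\mu$ on $Y=GL_m(A)^{2r}$. The following operations on consecutive pairs are families.

1. $(a,b)\mapsto(a,bP(a))$ and $(a,b)\mapsto(aP(b),b)$. The parameter is a polynomial $P$ of bounded degree with $P(1)=1$. The operations are defined where $P(a)$, respectively $P(b)$, is invertible.
2. $\mathbf t\,\mathbf t'\mapsto({}^{\mu(\mathbf t)}\mathbf t')\,\mathbf t$.
3. $(a,b)(c,d)\mapsto({}^kw,{}^kd)(ad^{-1},{}^db)$, where $k={}^ab$ and $w=b^{-1}c$.

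In operation 3, both sides have $\mu=k\,[w,d]\,{}^db^{-1}$. The operation is invertible: the second output pair determines $k$, and one then recovers $w,d,a,b,c$.

For sequences with entries in the stable elementary group $\mathcal E=E(A_0)$, write $\mathbf t\approx\mathbf t'$ if $\mathbf t\mathbf p\sim\mathbf t'\mathbf p'$ for all large $m$, where $\mathbf p,\mathbf p'$ are some sequences over $GL(A)$ with $\mu(\mathbf p)=\mu(\mathbf p')=1$. By operation 2, such padding can be moved to any position. Thus $\approx$ is an equivalence relation compatible with concatenation, and its classes form a monoid $\mathcal U$.

*The pairs $(g,1)$ and $(1,g)$ are trivial in $\mathcal U$.* Operation 1 gives $(g,1)\sim(g,g)\sim(1,g)$. Operation 3 gives $(a,1)(1,d)\sim(1,d)(ad^{-1},1)$. So the elements $g$ with $(g,1)$ trivial form a subgroup. If $N$ is a matrix over $A$ with $N^2=0$ and $\lambda\in F_0^\times$, operation 1 gives
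$$(1+N,1)\sim(1+N,1+\lambda N)\sim(1,1+\lambda N).$$
The first pair is padding. The elementary matrices of the form $1+\lambda N$ generate $\mathcal E$, which proves the claim.

*The commutator relations hold.* Operation 3 with $c=b$ now gives $(a,b)(b,d)=(ad^{-1},{}^db)$ in $\mathcal U$. Taking $d=a$ shows that $\mathcal U$ is a group and that $(b,a)=(a,b)^{-1}$. Taking $a=dd'$ gives the first relation below, inversion gives the second, and operation 1 gives the third:
$$(dd',b)=({}^dd',{}^db)(d,b),\qquad(a,bb')=(a,b)({}^ba,{}^bb'),\qquad(a,a)=1.$$
These are the defining relations of the nonabelian exterior square $\mathcal E\wedge\mathcal E$. As $\mathcal E$ is perfect, $\mathcal E\wedge\mathcal E$ is its universal central extension (Miller; see [BL]), with kernel $K_2(A_0)$. We obtain a surjection $\mathcal E\wedge\mathcal E\to\mathcal U$.

*Symbols die in $\mathcal U$.* It suffices to treat $\{\lambda,u\}$ with $u-1$ invertible, since such $u$ generate $A_0^\times$. For $c\in F^\times$, this symbol is $a\wedge b$, up to the sign convention, where
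$$a=\mathrm{diag}(\lambda,\lambda^{-1},1),\qquad b=\mathrm{diag}(cu,\,c,\,c^{-2}u^{-1}).$$
For general $c$, the elements $cu$, $c$, $c^{-2}u^{-1}$ and $1$ have pairwise disjoint spectra. So some $P\in F_0[t]$ has $P(1)=1$ and $P(b)=a^{-1}$. Hence $(a,b)\sim(1,b)$, which is trivial.

By the hypothesis on $K_2(A_0)$, the map $\mu:\mathcal U\to\mathcal E$ is therefore injective.

Now suppose $x\in GL(A)$ dies in both groups $K_1(A_i)$. Write $x=\mu(\mathbf t_i)$ with $\mathbf t_i$ a sequence over $E(A_i)$. Then $\mathbf t_1\approx\mathbf t_2$. Lemma 3.2, applied to the padded sequences, shows that $x$ is a product of commutators in $GL(A)$. ∎

## 4. Three kinds of henselian fields

We need henselian valued fields $k$ of three types. We write $\kappa$ for the residue field and $\Gamma$ for the value group.

- **Type I.** The henselization of a field $F$ at a valuation dominating $R$, of rational rank $1$, with $\kappa$ algebraic over $\mathbb F_p$.
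- **Type II.** The henselization of a field $F$ at a valuation dominating $R$, of rational rank $2$. Then $\Gamma\cong\mathbb Z^2$ and $\kappa$ is finite [Ab]. We also include two-dimensional local fields of mixed characteristic $(0,p)$, with their rank two valuations.
- **Type III.** A henselian discretely valued field of characteristic $0$ such that $\kappa$ is a global field of characteristic $p$.

Each type is stable under finite extensions. By [MS], $H^3(k)[n]=H^3(k,\mu_n^{\otimes2})$.

**Lemma 4.1.** In type I, $\operatorname{cd}k\le2$. In type II, if $v(u),v(w)$ is a basis of $\Gamma$, then $\psi\mapsto\psi\cup u\cup w$ is an isomorphism $H^1(\kappa,\mathbb Q/\mathbb Z)\to H^3(k)$. Moreover, all corestrictions on $H^3$ are injective in type II.

*Proof.* The maximal unramified extension $k^{nr}$ has cohomological dimension $\le2$. For $R=\mathbb Z_p$ this follows from $\operatorname{cd}\mathbb Q_p^{nr}=1$. For $R=\mathbb Z_p[[T]]$ it follows from Kato's theorem that the fraction field of the strict henselization of $R$ has dimension $2$ [Sa, Theorem 5.1]. For two-dimensional local fields see [K2].

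Since $\operatorname{cd}\kappa\le1$, we get $\operatorname{cd}k\le3$ and
$$H^3(k)=H^1(\kappa,K_2(k^{nr})\otimes\mathbb Q/\mathbb Z).$$

Let $M\subset K_2(k^{nr})$ be generated by the symbols $\{f,g\}$ with $f$ a unit. The quotient is $\Lambda^2\Gamma$. The functor $H^1(\kappa,-)$ is right exact on torsion modules. So the image of $H^1(\kappa,M\otimes\mathbb Q/\mathbb Z)$ is generated by corestrictions, from finite unramified extensions, of classes $\psi\cup f\cup g$ with $\psi$ unramified and $f$ a unit. These vanish, because units are norms in unramified extensions. Hence
$$H^3(k)=H^1(\kappa,\Lambda^2\Gamma\otimes\mathbb Q/\mathbb Z).$$

In type I this vanishes for all finite extensions, so $\operatorname{cd}k\le2$. In type II it is $\mathbb Q/\mathbb Z$. Corestriction is surjective on the top cohomology $H^3(-,\mu_\ell^{\otimes2})$, which has order $\ell$ on both sides. So it is injective. ∎

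From now on, $v$ denotes the rank one coarsening of the valuation, and $\kappa$, $\Gamma$ and "unramified" refer to $v$. Thus $v$ is discrete, with uniformizer $\pi$, except in the *irrational case*, where $k$ has type II and $\Gamma\cong\mathbb Z^2$ is dense in $\mathbb R$. In the discrete case of type II, $\kappa$ is a local field or a henselization of a global function field.

Put $U^i=\{1+x:v(x)\ge i\}$ and $U^+=\bigcup_{i>0}U^i$. A Brauer class is *tame* if an unramified extension splits it, and *wild* otherwise. Tame classes pair trivially with $U^+$. For discrete $v$, they are the classes $\alpha+(\psi,\pi)$ with $\alpha\in\mathrm{Br}(\kappa)$ and $\psi\in H^1(\kappa,\mathbb Q/\mathbb Z)$.

In type III, the map $\alpha\mapsto\pi\cup\alpha$ identifies $\mathrm{Br}(\kappa)$ with $H^3(k)$ [K2, Theorem 3]. For a unit $u$,
$$(\pi^ru)\cup(\alpha+(\psi,\pi))=r\alpha\pm(\psi,(-1)^r\bar u).\tag{3}$$
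We also use a theorem of Albert. If $[\kappa:\kappa^p]=p$ and $t\in\kappa\smallsetminus\kappa^p$, then
$$\mathrm{Br}(\kappa)[p]=\{(\psi,t):\psi\in H^1(\kappa,\mathbb Z/p)\}.\tag{4}$$

**Lemma 4.2.** In type III, let $L/k$ have degree $p$ and not be unramified. Then $\mathrm{cor}_{L/k}$ is injective on the $p$-primary part of $H^3(L)$.

*Proof.* If $L/k$ is totally ramified, then $\mathrm{cor}(\pi_L\cup\alpha)=N(\pi_L)\cup\alpha$, and $N(\pi_L)$ is a uniformizer.

Otherwise $L$ has residue field $\kappa^{1/p}=\kappa(\bar t)$ for a unit $t$. By (4), the elements of $H^3(L)[p]$ are the $\pi\cup(\psi,t)$ with $\psi\in H^1(\kappa,\mathbb Z/p)$. Corestriction sends $(\psi,\bar t)$ to $(\psi,\bar t^{\,p})$. This is the map induced by the Frobenius isomorphism $\kappa^{1/p}\to\kappa$, so it is injective. ∎

The next lemma is the main input for wild algebras. For related statements with discrete valuations, see [K1, Zh].

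**Lemma 4.3.** Let $k$ have type II or III, with $\operatorname{char}\kappa=p$. A wild class $\beta$ of order $p$ has index $p$, and $U^+\cup\beta=H^3(k)[p]$.

*Proof.* By restriction and corestriction, we may assume $\mu_p\subset k$. Identify $\mathrm{Br}(k)[p]$ with $K_2(k)/p$. Put $e=p\,v(p)/(p-1)$, and let $\mathrm{Fil}^j$ be the subgroup generated by $\{U^j,k^\times\}$. Then $\mathrm{Fil}^j=0$ for $j>e$. The Kummer characters of $U^e$ are exactly the unramified characters killed by $p$. In particular $\mathrm{Fil}^e$ is tame.

For nonzero $x,y$ of positive value, put $g=1+xy/(1-x)$. The Steinberg relation for $x(1-y)$ gives
$$\{x,g\}=\{(1-x)g,\,1-y\},\qquad\{1-x,1-y\}=\{x(1-y),g\}.\tag{5}$$
Hence $\{U^i,U^j\}\subset\mathrm{Fil}^{i+j}$.

In the discrete case, put $\omega=\Omega^1_\kappa\oplus\kappa\,d\log\pi$. In the irrational case, put $\omega=\kappa\otimes\Gamma$ and $d\log a=1\otimes v(a)$. In both cases $\dim_\kappa\omega=2$. Call $(x,u)$ a *frame* if $d\log x,\ d\log u$ is a basis of $\omega$. We prove two statements.

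**(i)** For a frame $(x,u)$ and $j>0$, we have $\mathrm{Fil}^j=\{U^j,x\}+\{U^j,u\}$.

**(ii)** For some frame $(x,u)$, one of the following holds:

- $\beta\in\{x,u\}+\mathrm{Fil}^j$ with $j>0$;
- $\beta\in\{1-x,u\}+\mathrm{Fil}^j$ with $0<v(x)<\min(j,e)$.

*The discrete case.* By [BK, §4], the rule $\bar c\,d\log a\mapsto\{1+c\pi^j,a\}$ defines a surjection $\omega\to\mathrm{Fil}^j/\mathrm{Fil}^{j+1}$. This gives (i).

Since $K_2(\kappa)/p=0$, a class outside $\mathrm{Fil}^1$ is congruent to $\{t,\pi\}$ with $\bar t\notin\kappa^p$. Otherwise $\beta\in\mathrm{Fil}^i\smallsetminus\mathrm{Fil}^{i+1}$ with $0<i<e$. Fix a unit $t$ with $\bar t\notin\kappa^p$. The surjection kills $d\bar c+i\bar c\,d\log\pi$, by the Steinberg relation.

If $p\nmid i$, it follows that $\beta\equiv\{1+c\pi^i,t\}$. If $p\mid i$, the surjection also kills $\kappa^pd\log t$ and $\kappa^pd\log\pi$. So it kills $\Omega^1_\kappa=d\kappa+\kappa^pd\log t$, and $\beta\equiv\{1+c\pi^i,\pi\}$ with $\bar c\notin\kappa^p$. This proves (ii).

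*The irrational case.* The valuation ring of $F$ is the union of the quadratic transforms along $v$ of a two-dimensional regular local ring. By [Ab], a sufficiently late transform has residue field $\kappa$ and parameters $u_0,w_0$ whose values form a basis of $\Gamma$. All later transforms have parameters that are Laurent monomials in $u_0,w_0$.

Let $\mathcal M\subset k^\times$ be generated by $u_0,w_0$ and the roots of unity of order prime to $p$. Expansion in the henselizations of these rings gives the following.

> **(E)** Modulo $U^{j'}$, for any fixed $j'>e$, every element of $U^j$ is a finite product of factors $1-m$ with $m\in\mathcal M$ and $v(m)\ge j$.

The bound $v(m)\ge j$ holds because distinct monomials have distinct values.

Put $G^j=\{U^j,u_0\}+\{U^j,w_0\}$. For $m'\in\mathcal M$ of positive value, (E) and (5) give
$$\{U^j,1-m'\}\subset G^j+\{U^{j+v(m')},1-m'\}.$$
Iteration shows that $\mathrm{Fil}^j=G^j$. For any frame $(x,u)$, the elements $u_0,w_0$ lie in $x^{\mathbb Z}u^{\mathbb Z}k^{\times p}U^\varepsilon$ for some $\varepsilon>0$. So (i) holds modulo $\mathrm{Fil}^{j+\varepsilon}$ for all $j$, and therefore holds.

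For (ii), call $\{1-m,m'\}$, with $m,m'\in\mathcal M$ and $v(m)>0$, a *term of level* $v(m)$. Then $\beta$ is $\{u_0^r,w_0\}$ plus a finite sum of terms. If $p\nmid r$, we are done. Otherwise let $i_0$ be the least level that occurs. Choose $m_p\in\mathcal M$ and $0<\varepsilon\le\min(v(p),i_0/p)$ with $-p\in m_pU^\varepsilon$. As long as the least level $i$ is less than $e$, proceed as follows.

- Suppose $i\notin p\Gamma$. Choose a frame $(m,u)$ in $\mathcal M$ with $v(m)=i$. For roots of unity $c\in\mathcal M$ we have $\{1-cm,m\}=0$. So the terms of level $i$ add up to $\{h,u\}$, with $h=\prod_l(1-c_lm)$. If $\sum c_l$ is a unit, (ii) holds. Otherwise $p$ divides $\sum c_l$, so $h\in U^{i+\varepsilon}$. Expand $h$ by (E).
- Suppose $i\in p\Gamma$. In each term of level $i$, write $m=m_1^p$. Put $i'=v(p)+i/p$, which exceeds $i$. Then $(1-m)(1-m_1)^{-p}\in(1-m_pm_1)U^{i'+\varepsilon}$. Replace the term by one term of level $i'$ and finitely many of level $\ge i+\varepsilon$.

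Along any chain of replacements, each step either raises the level by at least $\varepsilon$ or divides $e-i\in\Gamma\smallsetminus\{0\}$ by $p$. Since $\Gamma\cong\mathbb Z^2$, no infinite chain stays below $e$. By König's lemma the procedure stops. As $\beta\notin\mathrm{Fil}^e$, it stops with (ii).

*Removing the error term.* In the first case of (ii), use (i) to write
$$\beta=\{xh,u\}+\{x,g\}=\{xh,ug\}-\{h,g\},\qquad g,h\in U^j.$$
This doubles $j$.

In the second case, put $f=1-x$ and $i=v(x)$, and write $\beta=\{fh,u\}+\{x,g\}$ with $g,h\in U^j$. With $y=(g-1)f/x$, formula (5) gives
$$\beta=\{fh,\,u(1-y)\}+\{g/h,\,1-y\}.$$
This doubles $j-i$. In both cases the new pair is again a frame. After finitely many steps, $\beta=\{x,u\}$ or $\beta=\{1-x,u\}$ exactly. So $\beta$ has index $p$.

*The pairing.* Let $g\in U^e$. In the first case, $g\cup\beta=\{g,x,u\}$. In the second, $y=(g-1)(1-x)/x$ has positive value, and (5) gives $(1-y)\cup\beta=\{g,x,u\}$.

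The classes $\{g,x,u\}$ fill $H^3(k)[p]$. In the irrational case this is Lemma 4.1. In the discrete case, $\{x,u\}\equiv\{t,\pi\}$ modulo $\mathrm{Fil}^1$ with $\bar t\notin\kappa^p$. So by (4) these classes fill $\pi\cup\mathrm{Br}(\kappa)[p]=H^3(k)[p]$. ∎

## 5. The local theorem

Call $A$ *exact* if $(*)$ is exact, and put $Q(A)=k^\times\cup[A]$. Write $\mathrm{tr}$ for the transfer on $K_1$. The following construction goes back to Wang and Platonov.

Let $L/k$ be cyclic with generator $\sigma$, and suppose $A_L$ is exact. If $\theta=b\cup[A_L]$ is $\sigma$-invariant, then $\sigma(b)/b=\mathrm{Nrd}\,y$ for a unique $y\in K_1(A_L)$. Put $\delta(\theta)=\mathrm{tr}(y)$. Changing $b$ by $\mathrm{Nrd}\,c$ changes $y$ by $\sigma(c)/c$, whose transfer is trivial. So we obtain a homomorphism
$$\delta:Q(A_L)^\sigma/\mathrm{res}\,Q(A)\to SK_1(A).\tag{6}$$
By Hilbert 90, its image is $SK_1(A)\cap\mathrm{tr}\,K_1(A_L)$.

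Suppose $k'/k$ is finite and linearly disjoint from $L$, and $A_{Lk'}$ is exact. Taking norms shows that the corresponding map $\delta'$ over $k'$ satisfies $\mathrm{tr}\circ\delta'=\delta\circ\mathrm{cor}$.

**Lemma 5.1.** Let $\mathcal C$ be a class of division algebras of $\ell$-power degree, stable under extensions of the centre of degree prime to $\ell$. Suppose that for every $D/k$ in $\mathcal C$:

- Rost injectivity holds, $H^3(k)$ is $\ell$-divisible, and $Q(D)=H^3(k)[\deg D]$.
- For each cyclic subfield $L\subset D$ of degree $\ell$ over $k$, the centralizer of $L$ lies in $\mathcal C$, and $\mathrm{cor}_{L/k}$ is injective on the $\ell$-primary part of $H^3(L)$.

Then every $D\in\mathcal C$ is exact.

*Proof.* Induct on $n=\deg D$. Let $x\in D^\times$ have reduced norm $1$. Extensions of degree prime to $\ell$ are injective on $SK_1(D)$. After such an extension, a maximal subfield containing $x$ contains a cyclic extension $L/k$ of degree $\ell$. Then $x\in\mathrm{tr}\,K_1(D_L)$, and $D_L$ is exact by induction. Now
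$$\mathrm{cor}\,Q(D_L)\subset H^3(k)[n/\ell]=\ell\,Q(D)=\mathrm{cor}\,\mathrm{res}\,Q(D).$$
So the source of (6) is zero, and $x$ is trivial in $K_1(D)$. ∎

**Theorem 5.2.** Every central simple algebra over a field of type I, II or III is exact.

*Proof.* We may assume that $A=D$ is a division algebra of $\ell$-power degree. Type I follows from Lemma 4.1 and [Su1, Ya].

### Type II

We first show that every class $\beta$ of order $\ell$ has index $\ell$ and satisfies $Q(\beta)\ne0$. By Lemma 4.1 we may assume $\mu_\ell\subset k$. Take $u,w$ as in that lemma, and let $\epsilon$ be a Kummer generator for the degree $\ell$ extension of the finite residue field.

If $\ell\ne p$, then $\epsilon,u,w$ is a basis of $k^\times/\ell$. After replacing $u$ by a power prime to $\ell$, the class $\beta$ is either $\{\epsilon,u^aw^b\}$ or
$$\{u,w\}+\{\epsilon,u^aw^b\}=\{u\epsilon^b,w\epsilon^{-a}\}.$$
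Both claims follow from Lemma 4.1.

If $\ell=p$ and $\beta$ is wild, then $\operatorname{char}\kappa=p$ and Lemma 4.3 applies. A tame class in the irrational case has the form $\{\epsilon,u^aw^b\}$, which was just treated.

A tame class in the discrete case is $\alpha+(\psi,\pi)$. Every degree $p$ extension of $\kappa$ splits $\alpha$, so the index is $p$. If $\psi=0$, then $\pi\cup\beta\ne0$. Otherwise local class field theory gives a unit $a$ with $(\psi,\bar a)\ne0$, and then $a\cup\beta\ne0$.

Now let $D$ have period $\ell^n$, and put $\beta=\ell^{n-1}[D]$. Splitting $\beta$ and inducting on $n$ gives $\deg D=\ell^n$. Since $Q(\beta)\ne0$, we have $Q(D)=H^3(k)[\ell^n]$.

Suppose $a\cup[D]=0$. By [MS], $a=N_{L/k}(b)$ for a degree $\ell$ splitting field $L$ of $\beta$. Lemma 4.1 gives $b\cup[D_L]=0$. By induction $b$ is a reduced norm, and hence so is $a$. Lemma 5.1 finishes type II.

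### Type III

Let $p^m$ be the order of $[D]$ over $k^{nr}$, which we call the *wild period*. If $\ell\ne p$, then $m=0$. Write $p^m[D]=\alpha+(\psi,\pi)$, and let $Z/\kappa$ be the cyclic extension cut out by $\psi$.

The tame classes form a $p$-divisible group, since $\operatorname{char}\kappa=p$. So if $m\ge1$, the class $p^{m-1}[D]$ is congruent, modulo tame classes, to a wild class $\beta$ of order $p$.

**Step 1: the group $Q(D)$.** If $m\ge1$, the group $S=U^+\cup[D]$ is killed by $p^m$, and $p^{m-1}S=\mathrm{Br}(\kappa)[p]$ by Lemma 4.3. Induction on $j$ gives $\mathrm{Br}(\kappa)[p^j]\subset p^{m-j}S$, so $S=\mathrm{Br}(\kappa)[p^m]$. Together with (3), this gives, for all $m\ge0$,
$$Q(D)=\{\theta\in\mathrm{Br}(\kappa):p^m\theta_Z\in\langle\alpha_Z\rangle\}.\tag{7}$$

**Step 2: Rost injectivity.** We induct on $m$. At the same time we prove that some unit whose residue is not in $\kappa^p$ is a reduced norm.

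Let $m=0$, and let $d$ be the index of $\alpha_Z$, which equals its period. By [JW, 5.15], $D$ has ramification index $[Z:\kappa]$ and degree $d[Z:\kappa]$. So some reduced norm has valuation $d$.

If $a\cup[D]=0$, then (3) gives $d\mid v(a)$, so we may assume $a$ is a unit. By (3) again, $a$ is the norm of a unit $z$ in the unramified lift $\tilde Z$ of $Z$. The algebra $D_{\tilde Z}$ is unramified, and reduced norms are surjective over global function fields. Hence $z$ and $a$ are reduced norms.

For the extra assertion, take an unramified splitting field of $D$. Its residue field has an element whose norm has valuation $1$ at a completely split place of $\kappa$. Lift this element and take its norm.

Let $m\ge1$, and let $a\notin k^{\times p}U^+$. By (3) and (4), pairing $a$ with tame $p$-torsion classes gives all of $H^3(k)[p]$. So we may choose $\beta$ with $a\cup\beta=0$. By Lemma 4.3 and [MS], $a=N_{L/k}(b)$ for a degree $p$ splitting field $L$ of $\beta$. This extension is not unramified, and it lowers the wild period.

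If $a\cup[D]=0$, then $b\cup[D_L]=0$ by Lemma 4.2. By induction $b$, and hence $a$, is a reduced norm.

Next apply the same construction to any unit $a$ with $\bar a\notin\kappa^p$. Then $L$ must have residue field $\kappa^{1/p}$, and the norm induces the $p$th power map on residues. So the extra assertion descends from $D_L$ to $D$. Multiplying by the reduced norm it provides reduces the case $a\in k^{\times p}U^+$ to the case already treated.

**Step 3: $SK_1(D)\subset\mathrm{tr}\,K_1(D_L)$ for every finite unramified $L/k$.** Let $\mathrm{Nrd}\,x=1$, so that $x$ is a unit. The centre $Z'$ of the residue algebra $\bar D$ is normal over $\kappa$. Conjugation by a uniformizer $\Pi$ of $D$ induces a generator $\rho$ of $\mathrm{Aut}(Z'/\kappa)$ [JW, 1.7]. By Ershov's formula [Er],
$$1=\overline{\mathrm{Nrd}\,x}=N_{Z'/\kappa}(\mathrm{Nrd}_{\bar D}\bar x)^{\,c},\qquad c=\frac{\deg D}{\deg\bar D\,[Z':\kappa]}.$$
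Here $c$ is a power of $p$, and $c=1$ if $D$ is tame.

As $\operatorname{char}\kappa=p$, the element $\mathrm{Nrd}\,\bar x$ therefore has norm $1$ for $\langle\rho\rangle$. By Hilbert 90 it equals $\rho(z)/z$. Write $z=\mathrm{Nrd}\,\bar y$ for a unit $y\in D$. By Wang's theorem for the global field $Z'$, the residue of $x[\Pi,y]^{-1}$ is a product of commutators. So we may assume $\bar x=1$.

Then $x$ is a one-unit of a maximal subfield $M$. It is therefore a norm from the unramified $M$-algebra $M\otimes_kL\subset D_L$. This proves the claim.

**Step 4: $SK_1(D)=1$.** We treat three cases in turn.

*(a) Suppose $p^m[D]=0$.* Let $\mathcal C$ be the class of all such $D$. If $m\ge1$, Lemma 4.3 shows that $p^{m-1}[D]$ has a splitting field of degree $p$. A degree $p$ extension lowers the wild period by at most a factor $p$. So induction gives $\deg D=p^m$.

A degree $p$ subfield $L\subset D$ lowers the index to $p^{m-1}$. Hence it is not unramified, and its centralizer lies in $\mathcal C$. By (7), Step 2 and Lemma 4.2, Lemma 5.1 applies.

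*(b) Suppose $\psi=0$.* Let $L/k$ be the unramified lift of a constant field extension $\bar L/\kappa$ that splits $\alpha$. Then $D_L$ is exact by (a). Invariant Brauer classes descend along cyclic extensions. So by Step 3 and (7), every $x\in SK_1(D)$ has the form $\delta(\theta_{\bar L})$, with $\theta\in\mathrm{Br}(\kappa)$ and $p^m\theta_{\bar L}=0$.

Let $\Sigma$ be a nonempty finite set of places containing the supports of $\alpha$ and $\theta$. Choose a separable extension $\kappa'/\kappa$, of degree equal to the order of $\alpha$, which is totally ramified at every place of $\Sigma$. It splits $\alpha$. It is linearly disjoint from $\bar L$, both globally and locally at $\Sigma$.

Let $\theta'\in\mathrm{Br}(\kappa')$ have the same local invariants as $\theta$ at the places above $\Sigma$, and zero invariants elsewhere. Then $\mathrm{cor}\,\theta'=\theta$ and $p^m\theta'_{\bar L\kappa'}=0$.

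Let $k'$ be the unramified lift of $\kappa'$. Both $D_{k'}$ and $D_{Lk'}$ are exact by (a). Therefore
$$x=\mathrm{tr}\,\delta'(\theta'_{\bar L\kappa'})\in\mathrm{tr}\,SK_1(D_{k'})=1.$$

*(c) The general case.* Take $L=\tilde Z$. Then $D_L$ is exact by (b). An invariant element of $Q(D_L)$ has the form $\theta_Z$ with $\theta\in\mathrm{Br}(\kappa)$. Formula (7), applied to $D_L$ and to $D$, shows that $\theta\in Q(D)$. So the source of (6) is zero, and Step 3 finishes the proof. ∎

## 6. Proof of the main theorems

Let $\xi$ be either an element of $SK_1(A)$, or the class in $F^\times/\mathrm{Nrd}\,A^\times$ of an element $a$ with $a\cup[A]=0$. We show that $\xi$ is trivial. Both groups commute with filtered colimits of fields.

**Choice of a model.** By Lipman's resolution of singularities, $F$ has a regular projective model $\mathcal X$ over $R$. After a blow-up, its reduced closed fibre $X$ is a curve. Call a closed point $P$ *bad* if $\xi$ is nontrivial over $\operatorname{Frac}\mathcal O^h_{\mathcal X,P}$.

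Let $\eta$ be a generic point of $X$. By Theorem 5.2 for type III, $\xi$ dies over the function field of an étale neighbourhood of $\eta$ which has a section over a dense open subset $U$ of $\overline{\{\eta\}}$. No point of $U$ is bad. So every model has only finitely many bad points.

Blow up all bad points, and repeat. If this never stops, König's lemma gives an infinite chain of bad points $P_n$, each on the blow-up of the preceding one. By [Ab], the union of their local rings is a valuation ring whose henselization has fraction field of type I or II. That field is the colimit of the fields $\operatorname{Frac}\mathcal O^h_{P_n}$, which contradicts Theorem 5.2. So we may assume there are no bad points.

Choose a finite set $\mathcal P$ of closed points that contains the singular points of $X$ and meets every component. As in [HHK], consider three kinds of rings:

- the complete local rings $\hat R_P$, for $P\in\mathcal P$;
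- the rings $\hat R_U$ of formal functions along the components $U$ of $X\smallsetminus\mathcal P$;
- the completed localizations $\hat R_\wp$ of the $\hat R_P$ at the branches $\wp$ of $X$.

Let $F_P$, $F_U$, $F_\wp$ be their fraction fields, and put
$$F_1=\prod F_P,\qquad F_2=\prod F_U,\qquad F_0=\prod F_\wp.$$
For $\mathcal P$ large enough, the sections above lift to the rings $\hat R_U$. Then $\xi$ dies over both $F_1$ and $F_2$.

**This is a patching square.** Property (P2) is weak approximation.

Let $\mathcal L$ be a line bundle on $\mathcal X$. Formal gluing on the thickenings of $X$, followed by the theorem on formal functions, gives an exact sequence
$$0\to H^0(\mathcal X,\mathcal L)\to\prod\mathcal L(\hat R_P)\times\prod\mathcal L(\hat R_U)\to\prod\mathcal L(\hat R_\wp)\to H^1(\mathcal X,\mathcal L)\to0.\tag{8}$$
The passage to the limit is exact because the cohomology groups of the thickenings are finite and the other transition maps are surjective.

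Every height one prime of $\hat R_P$ or $\hat R_U$ lies over a curve on $\mathcal X$. Indeed, either it lies over a component of $X$, or its quotient ring is finite over $R$ and of dimension one. In the latter case it cannot lie over the generic point of $\mathcal X$. So the poles of any $f\in F_1\cap F_2$ are bounded by a divisor $\Delta$ on $\mathcal X$. Sequence (8) for $\mathcal O(\Delta)$ gives $f\in F$. This is (P1).

The rings $V_1=\prod\hat R_P[1/p]$, $V_2=\prod\hat R_U[1/p]$ and $F_0$ are $\mathbb Q_p$-Banach spaces. The module $H^1(\mathcal X,\mathcal O)$ is finitely generated over $\mathbb Z_p$; when $\dim R=2$, it even has finite length. By (8), $V_1+V_2$ has finite codimension in $F_0$, and it is therefore closed.

By (P2), there is a finite-dimensional subspace $V\subset F_1$ such that $V\oplus V_1\oplus V_2\to F_0$ is surjective. A continuous surjection of $\mathbb Q_p$-Banach spaces has a continuous linear section. This gives (P3).

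**Proof of Theorem B.** The fields $F_\wp$ are two-dimensional local fields of mixed characteristic. So $SK_1(A_0)=1$ by Theorem 5.2, and Proposition 3.1(a) gives the first assertion. The second follows from Kato's theorem that $H^3(F)\to\prod_vH^3(F_v)$ is injective [K3, Proposition 5.2]. ∎

**Proof of Theorem A.** We check the hypothesis of Proposition 3.1(b). Let $k=F_\wp$ and $N=\mathrm{Nrd}(A_k^\times)$. The reduced norm on $K_2$ sends $\{\lambda,u\}$ to $\{\lambda,\mathrm{Nrd}\,u\}$. By Theorem M, it suffices to show that $\{k^\times,N\}$ generates $K_2(k)$.

By Theorem 5.2 and Lemma 4.1, $k^\times/N$ is finite cyclic. Let $g$ generate it. Then $K_2(k)/\{k^\times,N\}$ is generated by $\{g,g\}=\{g,-1\}$, which has order at most $2$.

Suppose this class is nonzero. Then $N'=Nk^{\times2}$ has index $2$ and does not contain $-1$. For $y\in N'$, the relation $\{-y,1+y\}=0$ forces $1+y\in N'$. So $N'$ is closed under addition. This is impossible, because $-1$ is a sum of squares in $\mathbb Q_p$.

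Proposition 3.1(b) now shows that $\xi$ is trivial. ∎

**Proof of Theorem C.** Choose an open central subgroup $\Gamma_0\cong\mathbb Z_p$ of $G$. The algebra $QG$ is semisimple and finite-dimensional over $\operatorname{Frac}\mathbb Z_p[[\Gamma_0]]$ [RW1]. Apply Theorem A to its simple factors. ∎

## References

- [Ab] S. Abhyankar, *On the valuations centered in a local domain*, Amer. J. Math. 78 (1956).
- [Bh] N. Bhaskhar, *Reduced Whitehead groups of prime exponent algebras over p-adic curves*, Doc. Math. 26 (2021).
- [BK] S. Bloch, K. Kato, *p-adic étale cohomology*, Publ. Math. IHÉS 63 (1986).
- [BL] R. Brown, J.-L. Loday, *Van Kampen theorems for diagrams of spaces*, Topology 26 (1987).
- [CPS] J.-L. Colliot-Thélène, R. Parimala, V. Suresh, *Patching and local-global principles for homogeneous spaces over function fields of p-adic curves*, Comment. Math. Helv. 87 (2012).
- [DT] N. Dunfield, W. Thurston, *Finite covers of random 3-manifolds*, Invent. Math. 166 (2006).
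- [Er] Yu. Ershov, *Henselian valuations of division rings and the group SK₁*, Mat. Sb. 117 (1982).
- [FK] T. Fukaya, K. Kato, *A formulation of conjectures on p-adic zeta functions in noncommutative Iwasawa theory*, Amer. Math. Soc. Transl. (2) 219 (2006).
- [HHK] D. Harbater, J. Hartmann, D. Krashen, *Applications of patching to quadratic forms and central simple algebras*, Invent. Math. 178 (2009).
- [Hu] Y. Hu, *Reduced norms of division algebras over complete discrete valuation fields of local-global type*, arXiv:1902.06534.
- [JN] H. Johnston, A. Nickel, *An unconditional proof of the abelian equivariant Iwasawa main conjecture and applications*, arXiv:2010.03186.
- [JW] B. Jacob, A. Wadsworth, *Division algebras over Henselian fields*, J. Algebra 128 (1990).
- [K1] K. Kato, *A generalization of local class field theory by using K-groups I, II*, J. Fac. Sci. Univ. Tokyo 26 (1979), 27 (1980).
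- [K2] K. Kato, *Galois cohomology of complete discrete valuation fields*, Lecture Notes in Math. 967 (1982).
- [K3] K. Kato, *A Hasse principle for two dimensional global fields*, J. reine angew. Math. 366 (1986).
- [Kr] D. Krashen, *Field patching, factorization and local-global principles*, arXiv:0909.3115.
- [La] I. Lau, *Thoughts on the reduced Whitehead group of the Iwasawa algebra*, arXiv:1101.1598.
- [Ma] H. Matsukawa, *Twisted K-theory and reduced norms over global and higher local fields*, arXiv:2611.29825.
- [Me] A. Merkurjev, *Invariants of algebraic groups*, J. reine angew. Math. 508 (1999).
- [MS] A. Merkurjev, A. Suslin, *K-cohomology of Severi–Brauer varieties and the norm residue homomorphism*, Izv. Akad. Nauk SSSR 46 (1982).
- [Pe] Z. Pei, *Reduced unitary Whitehead groups over function fields of p-adic curves*, arXiv:2604.06617.
- [PPS] R. Parimala, R. Preeti, V. Suresh, *Local-global principle for reduced norms over function fields of p-adic curves*, Compos. Math. 154 (2018).
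- [RW1] J. Ritter, A. Weiss, *Toward equivariant Iwasawa theory II*, Indag. Math. 15 (2004).
- [RW2] J. Ritter, A. Weiss, *On uniqueness in equivariant Iwasawa theory*, arXiv:2608.22601.
- [Sa] S. Saito, *Arithmetic on two dimensional local rings*, Invent. Math. 85 (1986).
- [Se] J.-P. Serre, *Local Fields*, Springer, 1979.
- [So] A. Soman, *On triviality of the reduced Whitehead group over Henselian fields*, Arch. Math. 113 (2019).
- [Su1] A. Suslin, *Algebraic K-theory and the norm residue homomorphism*, J. Soviet Math. 30 (1985).
- [Su2] A. Suslin, *SK₁ of division algebras and Galois cohomology*, Adv. Soviet Math. 4 (1991).
- [Wi] M. Witte, *On a localisation sequence for the K-theory of skew power series rings*, J. K-Theory 11 (2013).
- [Ya] V. Yanchevskii, *The commutator subgroups of simple algebras with surjective reduced norms*, Dokl. Akad. Nauk SSSR 221 (1975).
- [Zh] Y. Zhao, *Brauer p-dimension of henselian discretely valued fields over characteristic p>0*, arXiv:2410.02938.
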